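\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}

\title{Smooth Approximation and Gray Stability\\ for Confoliations in 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Oertel and \'Swi\c atkowski proved that contact structures joined by a $\sigma$-deformation are isotopic. We obtain the same conclusion for every $C^1$-continuous path of confoliations whose torus leaves have nontrivial linear holonomy and which avoids foliations by planes and by cylinders. A single torus leaf with trivial linear holonomy, present at a single instant, can change the isotopy class. Each confoliation on such a path determines one isotopy class of contact structures and is a $C^\infty$-limit of members of that class.

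The last assertion is a case of a smooth version of the Eliashberg--Thurston theorem, which we also prove: every smooth confoliation of a closed 3-manifold, except the foliation of $S^2\times S^1$ by spheres, is a $C^\infty$-limit of contact structures.
\end{abstract}

\section{Introduction}

Throughout, $M$ is a closed connected oriented 3-manifold, and plane fields are cooriented and of class $C^\infty$.

\begin{defn}
Fix a volume form and write $\alpha\wedge d\alpha=Q(\alpha)\,\vol$. The plane field $\xi=\ker\alpha$ is a {\it confoliation} if $Q(\alpha)\ge0$, and a {\it contact structure} if $Q(\alpha)>0$. We put $Z(\xi)=\{Q(\alpha)=0\}$.
\end{defn}

Oertel and \'Swi\c atkowski \cite{OS} call $\xi$ a {\it $\sigma$-confoliation} if $Z(\xi)$ is a compact surface tangent to $\xi$ with no closed component. A {\it $\sigma$-deformation} is a smooth path of these along which the surface changes by isotopy and by finitely many additions or removals of 0- and 1-handles. They prove that a $\sigma$-confoliation can be deformed to a contact structure, and that contact structures joined by a $\sigma$-deformation are isotopic. Thus a $\sigma$-confoliation determines a contact structure. We ask for which confoliations this remains true. The answer is phrased in terms of leaves.

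\begin{defn}
Let $\mathcal G$ be the group generated by the flows of all vector fields tangent to the confoliation $\xi$. A {\it leaf} is a $\mathcal G$-orbit contained in $Z(\xi)$. The leaves form a lamination by surfaces (Section \ref{Minimal}), and a compact leaf is called {\it closed}. A {\it minimal set} is a minimal nonempty closed union of leaves. A leaf is {\it neutral} if the holonomy of every loop in it has derivative $1$. A minimal set is {\it neutral} if all its leaves are.
\end{defn}

\begin{defn}\label{AdmissibleDef}
A confoliation is {\it admissible} if
\begin{enumerate}
\item[(1)] no neutral leaf is a sphere or a torus;
\item[(2)] it is neither a foliation by planes nor a foliation by cylinders.
\end{enumerate}
\end{defn}

Sphere leaves occur only in the product foliation of $S^2\times S^1$, which no path of confoliations joins to a contact structure \cite{ET}. Condition (2) is vacuous unless $M$ is a torus bundle; see \cite{V}. Our main result is the following.

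\begin{thm}\label{MainThm} {\bf Confoliation Deformation Theorem.}
\begin{enumerate}
\item[(1)] An admissible confoliation $\xi$ is a $C^\infty$-limit of contact structures, and all contact structures in some $C^1$-neighborhood of $\xi$ belong to one isotopy class $[\xi]$.
\item[(2)] The class $[\xi]$ is constant along every $C^1$-continuous path of admissible confoliations. In particular, two contact structures joined by such a path are isotopic.
\end{enumerate}
\end{thm}

A $\sigma$-confoliation has no leaves at all, so it is admissible. Theorem \ref{MainThm} makes no assumption on the shape of $Z(\xi)$ or on how it varies. Neither condition in Definition \ref{AdmissibleDef} can be deleted (Section \ref{Examples}).

The theorem should be compared with two results later than \cite{OS}. Vogel \cite{V} proved uniqueness in a $C^0$-neighborhood for the admissible confoliations which have {\it no} torus leaf, and pointed out that torus leaves destroy uniqueness in that topology. Bowden \cite[Proposition 4.3]{B} treated families of foliations admitting linear deformations to contact structures, which rules out neutral closed leaves of {\it every} genus. We allow non-neutral tori, including boundaries of Reeb components, together with arbitrary closed leaves of higher genus. Our uniqueness assertion is deduced from Vogel's theorem by a short argument in Section \ref{Proof}. Most of our work goes into the existence assertion, which holds in complete generality.

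\begin{thm}\label{ApproxThm} {\bf Smooth Approximation Theorem.}
Every confoliation, except the foliation of $S^2\times S^1$ by spheres, is a $C^\infty$-limit of contact structures.
\end{thm}

Eliashberg and Thurston \cite{ET} proved this with $C^0$ in place of $C^\infty$, and showed that the exception is necessary. Smooth approximation was known for confoliations without leaves \cite{A,ET}, when every minimal set has nontrivial linear holonomy \cite{ET}, and in special cases such as fibrations. To our knowledge the general statement was available only in the $C^0$ topology; compare the survey \cite{Ma}. There are two difficulties. Neutral closed leaves, whose holonomy may be infinitely tangent to the identity, are eliminated in Section \ref{Closed}. Foliations without holonomy, where small denominators intervene, are treated in Section \ref{NoHolonomy}.

In the absence of neutral minimal sets, Gray stability holds with any number of parameters.

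\begin{thm}\label{FamilyThm}
Let $\mathcal N$ be the space of confoliations without neutral minimal sets, with the $C^\infty$ topology. There is a homotopy $H_s:\mathcal N\to\mathcal N$, $s\in[0,1]$, with $H_0=\id$, such that $H_s(\xi)$ is contact whenever $s>0$. Hence the inclusion of the space of contact structures into $\mathcal N$ is a homotopy equivalence.
\end{thm}

For foliations this is essentially the linear deformation theorem of \cite{ET} combined with the convexity argument of \cite{B}; parametric results without closed leaves are also in \cite{V}. We need it for all confoliations, and we begin with a short proof by duality.

Theorem \ref{ApproxThm} produces sequences and not paths. This is unavoidable, since irrational linear foliations of $T^3$ have no deformation to contact structures \cite[Corollary 9.11]{V}. We have not determined whether every admissible confoliation has such a deformation, nor how much of Theorem \ref{FamilyThm} survives in the presence of neutral leaves of higher genus.

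\section{Confoliations without neutral minimal sets}\label{Minimal}

Flowing a transverse arc successively along two independent vector fields tangent to $\xi$ gives a box chart in which $\xi=\ker(dz-p\,dx)$ and $p(x,0,z)=0$. Here $Q$ is a positive multiple of $\partial p/\partial y$. Each square $\{z=\text{const}\}$ lies in one $\mathcal G$-orbit. If that orbit is a leaf, then $p=0$ on the square. So the union of the leaves, which is the closed set $\bigcap_{\Phi\in\mathcal G}\Phi(Z(\xi))$, is a lamination tangent to $\xi$. Its holonomy maps extend smoothly to transverse arcs. We use the following known results.

\begin{fact}\label{ClassicalFact}
(1) A confoliation with a sphere leaf is the foliation of $S^2\times S^1$ by spheres \cite[Proposition 1.3.9]{ET}.

(2) A neutral minimal set is either a closed leaf, or all of $M$, and in the latter case $\xi$ is a foliation without holonomy.
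\end{fact}

Part (2) combines Sacksteder's theorem on exceptional minimal sets of pseudogroups \cite{Sa} with a theorem of Ghys on minimal foliations. See \cite[Section 1.2]{ET}, and also \cite{V} for their use with confoliations.

The next lemma uses the Hahn--Banach theorem in the manner of Sullivan \cite{Su}. The measures in its proof are relatives of the automorphic measures of Douady and Yoccoz \cite{DY}. Define $B$ by $\alpha\wedge d\beta+\beta\wedge d\alpha=B(\alpha,\beta)\,\vol$.

\begin{lemma}\label{DualityLemma}
If $\xi=\ker\alpha$ has no neutral minimal set, there is a 1-form $\beta$ with $B(\alpha,\beta)>0$ on $Z=Z(\xi)$.
\end{lemma}

\begin{proof}
Suppose not. Then the subspace $\{B(\alpha,\beta)|_Z\}$ of $C^0(Z)$ misses the open cone of positive functions. So there is a probability measure $\mu$ on $Z$ with $\int B(\alpha,\beta)\,d\mu=0$ for all $\beta$.

Take a vector field $N$ with $\alpha(N)=1$ and put $\theta=-\iota_Nd\alpha$. At points of $Z$ we have $d\alpha=\theta\wedge\alpha$. For $X$ tangent to $\xi$, choose $\beta_X$ with $\alpha\wedge\beta_X=\iota_X\vol$. Differentiating this equation, we find for every smooth function $f$ that
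$$B(\alpha,f\beta_X)=-(Xf+cf)\ \text{ on } Z,\qquad c=\operatorname{div}X-2\theta(X).$$
If $\varphi_t$ is the flow of $X$, then $f_t=(f\circ\varphi_t)\exp\int_0^tc\circ\varphi_s\,ds$ satisfies $\partial_tf_t=Xf_t+cf_t$. Hence $\int f_t\,d\mu$ is constant. It follows that the support of $\mu$ is $\mathcal G$-invariant, and so is a closed union of leaves.

Along leaves $\mathcal L_X\alpha=\theta(X)\alpha$, so there $\Phi^*\alpha=J_\Phi\alpha$ for each $\Phi\in\mathcal G$, with $J_\Phi$ positive and continuous. The constancy of $\int f_t\,d\mu$ gives, for Borel sets $U$,
\begin{equation}\label{MeasureEq}
\mu(\Phi(U))=\int_U \operatorname{Jac}(\Phi)\,J_\Phi^{-2}\,d\mu .
\end{equation}

The support of $\mu$ contains a minimal set, which is not neutral. So it contains a point $x$ fixed by some $\Phi\in\mathcal G$ with $J=J_\Phi(x)<1$. Flows of tangent vector fields vanishing at $x$ act trivially on $T_xM/\xi_x$, and their derivatives on $\xi_x$ generate $GL^+(\xi_x)$. Composing with such flows, we arrange that $d\Phi$ acts on $\xi_x$ as a scalar $k$ with $\sqrt J<k<1$. The eigenvalues of $d\Phi_x$ are then $k,k,J$, so $x$ has arbitrarily small neighborhoods $U$ with $\Phi(U)\subset U$. But the integrand in (\ref{MeasureEq}) equals $k^2/J>1$ at $x$, whence $\mu(\Phi(U))>\mu(U)$ for small $U$. This is a contradiction.
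\end{proof}

\begin{proof}[Proof of Theorem \ref{FamilyThm}]
Represent each plane field by its unit defining form $\alpha$, for a fixed metric. The conclusion of the lemma is equivalent to the existence of $C>0$ with $B(\alpha,\beta)+CQ(\alpha)>0$ on $M$. This condition is open in $\alpha$ and convex in $\beta$. A partition of unity on the metrizable space $\mathcal N$ gives a continuous choice $\beta=\beta(\alpha)$. The expression
$$Q(\alpha+s\beta)=(1-Cs)Q(\alpha)+s\big(B(\alpha,\beta)+CQ(\alpha)\big)+s^2Q(\beta)$$
is positive for $0<s\le\epsilon$, with $\epsilon$ locally uniform in $\alpha$. A second partition of unity gives a continuous choice of $\epsilon(\alpha)>0$. Put $H_s(\xi)=\ker(\alpha+s\,\epsilon(\alpha)\beta(\alpha))$.
\end{proof}

\begin{remark}
Both proofs apply to non-coorientable confoliations, using forms with values in the flat line bundle $TM/\xi$ and replacing $\Phi$ by $\Phi^2$. With Gray's theorem, they recover the theorem of \cite{OS} in that case too.
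\end{remark}

\section{Eliminating neutral closed leaves}\label{Closed}

This section is devoted to the following.

\begin{proposition}\label{ClosedProp}
Suppose that $\xi$ has no sphere leaf and that $M$ is not a minimal set. Then $\xi$ is a $C^\infty$-limit of confoliations without neutral minimal sets.
\end{proposition}

We prove it after five lemmas. The first is Haefliger's theorem \cite{H}, whose proof we adapt to confoliations.

\begin{lemma}\label{HaefligerLemma}
The union $\mathcal K$ of the closed leaves is compact. A closed leaf passing close enough to a given closed leaf $\Sigma$ is a graph over $\Sigma$, $C^\infty$-close to $\Sigma$. A non-neutral closed leaf is isolated among closed leaves.
\end{lemma}

\begin{proof}
Choose closed leaves $\Sigma_1,\dots,\Sigma_m$ whose classes span the classes of all closed leaves in $H_2(M;\R)$. A loop missing the $\Sigma_j$ has intersection number zero with every closed leaf.

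A noncompact leaf $\Lambda$ has infinitely many plaques in some compact box. So it has three plaques $P_1<P_2<P_3$ with no $\Sigma_j$ between $P_1$ and $P_3$. Close up a vertical segment from $P_1$ to $P_3$ by a path in $\Lambda$. Any closed leaf meeting the segment would have nonzero intersection number with this loop. Hence $P_2$, and with it $\Lambda$, misses the invariant set $\overline{\mathcal K}$. Thus $\mathcal K$ is closed.

Let a closed leaf $\Sigma'\ne\Sigma$ pass very near $\Sigma$, and lift standard generators of $\pi_1(\Sigma)$ to $\Sigma'$. If a lift is not closed, close it by a vertical segment and push the loop slightly in the vertical direction. We obtain a loop missing the $\Sigma_j$ which meets $\Sigma'$, always with the same sign. This is impossible. So all lifts close up, and $\Sigma'$ is a graph. It is $C^\infty$-close to $\Sigma$ by smooth dependence on initial conditions. Such graphs give fixed points of the holonomy of $\Sigma$, which proves the last assertion.
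\end{proof}

Let $\Sigma$ be a closed leaf of positive genus, with a metric of area $1$. We identify 2-forms on $\Sigma$ with functions, and write $|\cdot|$ and $\|\cdot\|$ for the pointwise and supremum norms on $\Sigma$. In a collar $\Sigma\times I$ we have $\xi=\ker(dz+a)$, where $a=a(z)$ is a family of 1-forms on $\Sigma$ with $a(0)=0$. Writing $d$ for the differential on $\Sigma$ and $'$ for $\partial/\partial z$, we have $Q=da+a'\wedge a$ up to a positive factor. Replacing $a$ by $a+\beta$ increases this by the {\it gain}
\begin{equation}\label{GainEq}
d\beta+\beta'\wedge a+a'\wedge\beta+\beta'\wedge\beta .
\end{equation}
Call a compactly supported $\beta$ {\it strict} if its gain is nonnegative, and positive wherever $\beta\neq0$. After a strict perturbation, every closed leaf is an old closed leaf on which both $\beta$ and the gain vanish.

\begin{lemma}\label{TransversalLemma}
There are $\kappa\in(0,1/4]$ and a finite set $\mathcal B$ of closed non-exact 1-forms on $\Sigma$ such that, for every harmonic 1-form $h$, some $b\in\mathcal B$ satisfies $b\wedge h\ge4\kappa\|h\|\,|b|$ everywhere.
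\end{lemma}

\begin{proof}
Let $\|h\|=1$. The vector field dual to $h$ preserves area, so it has a nonconstant recurrent orbit. Closing this orbit in a flow box and resolving double points, we get a simple closed curve on which $h$ is positive. Take a thin annulus around it, with coordinates $(x,y)\in S^1\times(-1,1)$ such that $h(\partial_x)>0$. Let $\chi\geq0$ be a bump function. For the right sign, $b=\pm\chi(y)\,dy$ satisfies $b\wedge h\ge c|b|$ with $c>0$. It is not exact, by Stokes' theorem. The inequality persists for nearby $h$ with $c/2$ in place of $c$, and the unit sphere of harmonic forms is compact.
\end{proof}

\begin{lemma}\label{CollarLemma}
(1) The collar can be chosen so that $a=zh+O(z^2)$ with $h$ harmonic. The leaf $\Sigma$ is neutral if and only if $h=0$.

(2) If $\Sigma$ is neutral, the collar can be chosen so that $d{*}(ga)=0$ for a positive function $g$ with $g|_{z=0}=1$, and so that the closed leaves meeting the collar are exactly the levels $\Sigma\times\{z\}$ with $a(z)=0$.
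\end{lemma}

\begin{proof}
Put $h=a'(0)$. Since $Q=z\,dh+O(z^2)\ge0$, the form $h$ is closed. The linear holonomy of a loop is $\exp(-\oint h)$. Substituting $e^Fz$ for $z$, where $F\in C^\infty(\Sigma)$, adds $dF$ to $h$. This proves (1).

Now let $a=O(z^2)$, and consider the equations
$$d{*}\big(d\phi+a(x,\phi(x))\big)=0,\qquad \int_\Sigma\phi=c$$
for $\phi\in C^{2,1/2}(\Sigma)$. Their linearization at $\phi=0$ is $\phi\mapsto(d{*}d\phi,\int\phi)$, an isomorphism onto $\{f\in C^{0,1/2}:\int f=0\}\times\R$. So for small $c$ there is a unique small solution $\phi_c$. It is smooth in $(x,c)$ by elliptic regularity, and $g=\partial_c\phi_c$ equals $1$ at $c=0$. Use $c$ as the new coordinate. The form $dz+a$ becomes $g\,dc+(d\phi_c+a(x,\phi_c))$, which gives the first property. By Lemma \ref{HaefligerLemma}, a nearby closed leaf is the graph of a small solution of $d\phi+a(x,\phi)=0$. By uniqueness it is a level.
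\end{proof}

Let $\mathcal H$ be the projection onto harmonic forms. Elliptic $L^p$ estimates with $p>2$ give
\begin{equation}\label{HodgeEq}
\|a-\mathcal Ha\|\le C_\Sigma\big(\|da\|+\|d{*}a\|\big).
\end{equation}
A {\it harmonic collar} is a compact collar as in Lemma \ref{CollarLemma}(2), so thin that $C_\Sigma\|d\log g\|\le\kappa/2$ on each level. A level is {\it flat} if $a$ vanishes there to infinite order. We treat the levels which are not flat first, by a variant of the perturbation in \cite[Proposition 2.6.1]{ET}.

\begin{lemma}\label{FiniteLemma}
Suppose that in a harmonic collar $a=z^nh+O(z^{n+1})$, with $n\ge2$ and $h\ne0$. There are arbitrarily $C^\infty$-small perturbations to confoliations, supported arbitrarily near $\Sigma$, which create no closed leaf and after which $\Sigma$ is not a neutral leaf.
\end{lemma}

\begin{proof}
From $Q=z^ndh+O(z^{n+1})\ge0$ we get $dh\ge0$, so $dh=0$ by Stokes' theorem. Also $d{*}h=0$. Choose $b$ for $h$ by Lemma \ref{TransversalLemma}. The gain of $\beta=u(z)b$ is
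\begin{equation}\label{ShearEq}
u'\,b\wedge a-u\,b\wedge a'.
\end{equation}
Since $|b|\le C\,b\wedge h$, this equals $\big(z^nu'(1+O(z))-nz^{n-1}u(1+O(z))\big)\,b\wedge h$.

Let $\varphi\ge0$ be a bump function with small support, equal to $1$ near $0$, with $z\varphi'\le0$. For small $s>0$, take $u=-s\varphi$ if $n$ is odd and $u=-sz\varphi$ if $n$ is even. In both cases the gain is nonnegative, and it is positive where $\beta\ne0$ and $z\ne0$.

If $n$ is even, $\beta$ is strict, and $a+\beta=-szb+O(z^2)$ shows that $\Sigma$ is no longer neutral. If $n$ is odd, a leaf through a point where $\beta\ne0$ would lie locally in $\{z=0\}$. But this surface is not tangent to the new plane field at such a point. So $\beta$ vanishes on all leaves, and $\Sigma$ is not one of them.
\end{proof}

The next lemma is the main step. Its idea is to insert a rotating family of closed forms which dominates $a$, between two levels where $\|a\|$ reaches a small threshold. At those two levels $a$ is nearly harmonic, and this lets the inserted family die out without loss of positivity.

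\begin{lemma}\label{FlatLemma}
In a harmonic collar $\Sigma\times I$, suppose that $\{z:a(z)=0\}$ is nowhere dense and misses $\partial I$. Let $S\subset I$ be a compact set of flat levels. There are arbitrarily $C^\infty$-small strict perturbations, supported arbitrarily near $\Sigma\times S$, whose gain is positive on $\Sigma\times S$.
\end{lemma}

\begin{proof}
Fix $k\ge1$; we construct a $C^k$-small perturbation. Put $\epsilon=1/(k+2)$ and $\delta=\epsilon/2$. For small $\rho>0$, consider the components $J=(z_-,z_+)$ of $\{z:\|a(z)\|<\rho\}$ which meet $S$. Their lengths tend uniformly to $0$ with $\rho$, since the zero set of $a$ is nowhere dense. In particular they avoid $\partial I$, and $\|a(z_\pm)\|=\rho$. We work on each $\Sigma\times J$ separately. All constants are independent of $\rho$ and $J$.

\medskip\noindent
{\bf Step 1. Estimates and rescaling.}
Taylor's formula at a flat level gives $|J|\ge c_N\rho^{1/N}$ for every $N$. In particular there are finitely many $J$. On a coordinate cube of side $s$, and for $j<N$, we have the interpolation inequality
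$$|\nabla^ja|\le C\big(s^{-j}\sup|a|+s^{N-j}\sup|\nabla^Na|\big).$$
Taking $s=c_N\rho^{1/N}$ with $N$ large, we find that all derivatives of $a$ of order at most $k+1$ are $O(\rho^{1-\delta})$ on $\Sigma\times \overline J$.

The confoliation inequality now gives $da\ge-C\rho^{2-\delta}$. Since $\int_\Sigma da=0$, it follows that $\int_\Sigma|da|\le 2C\rho^{2-\delta}$. Comparing $da$ with its averages over discs of radius $\rho^{1/3}$, we obtain $\|da\|=O(\rho^{4/3-\delta})=o(\rho)$. Also $\|d{*}a\|\le\rho\|d\log g\|$. So (\ref{HodgeEq}) gives $\|a-\mathcal Ha\|\le\kappa\rho$ on $\overline J$ for small $\rho$.

Put
$$\lambda=\rho^\epsilon,\qquad t=(z-z_-)/\lambda\in[0,L],\qquad A=a/\rho,\qquad r=\rho/\lambda,$$
and denote $\partial/\partial t$ by a dot. Then $|A|\le1$. As $\rho\to0$, the quantities $r$, $1/L$, $\sup|\dot A|$ and $\sup|\ddot A|$ tend to $0$. At $t=0$ and $t=L$ we have $\|A-\mathcal HA\|\le\kappa$ and $\|\mathcal HA\|\ge3/4$. Apply Lemma \ref{TransversalLemma} to $\mathcal HA(0)$ and to $-\mathcal HA(L)$. For small $\rho$ we get $b_\pm\in\mathcal B$ with
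\begin{equation}\label{EndsEq}
b_-\wedge A\ge\kappa|b_-|\ \text{ for }t\le5,\qquad -b_+\wedge A\ge\kappa|b_+|\ \text{ for }t\ge L-5.
\end{equation}
There are finitely many possible pairs $(b_-,b_+)$, so choices depending on this pair do not affect the uniformity of constants.

We look for $\beta=\rho(KV+rw)$, where $K$ is a large constant, $V(t)$ is a closed 1-form, and $w(t)$ is a 1-form. By (\ref{GainEq}), its gain is $\rho r\,(G+dw+rR)$, where
\begin{align*}
G&=K(\dot V\wedge A+\dot A\wedge V)+K^2\,\dot V\wedge V,\\
R&=\dot w\wedge(A+KV)+(\dot A+K\dot V)\wedge w+r\,\dot w\wedge w .
\end{align*}

\medskip\noindent
{\bf Step 2. The rotating family $V$.}
Let $\psi$ be a smooth nondecreasing function equal to $0$ for $t\le0$, to $e^{-1/t}$ on $(0,5]$, and to $1$ for $t\ge6$. Since $\dim H^1(\Sigma)\ge2$, there is a smooth path $p(\tau)$, $\tau\in[0,1]$, of closed non-exact forms from $b_-$ to $b_+$. Choose a smooth path of closed forms $q(\tau)$ with $\int q\wedge p=1$. We take both paths constant on $[0,1/3]$ and on $[2/3,1]$. Define $\vartheta$ by
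$$\vartheta(0)=0,\qquad\dot\vartheta=\omega\,\psi(t-4)\psi(L-4-t),$$
with $\omega\in[1,2]$ chosen so that $\vartheta(L)\in2\pi\Z$. Put
$$V=\psi(t)\psi(L-t)\big(\cos\vartheta\cdot p(t/L)+\sin\vartheta\cdot q(t/L)\big).$$
Each derivative of $V$ is bounded independently of $L$. We have $V=\psi(t)b_-$ for $t\le4$ and $V=\psi(L-t)b_+$ for $t\ge L-4$. From now on we describe only the end $t=0$. The other is symmetric, by the sign in (\ref{EndsEq}).

Since $\psi\le25\dot\psi$ on $[0,5]$, for small $\rho$ we have
\begin{equation}\label{TailEq}
G\ge\tfrac12K\kappa\,\dot\psi(t)\,|b_-|\qquad\text{for }0\le t\le4.
\end{equation}
Next,
$$\int_\Sigma\dot V\wedge V=\psi(t)^2\psi(L-t)^2\big(\dot\vartheta+O(1/L)\big),$$
where the error term occurs only on $[L/3,2L/3]$. For large $L$ this integral is nonnegative, and for each $t_0>4$ it has a positive lower bound on $[t_0,L-t_0]$ independent of $L$. Fix $t_0$ so near $4$ that $\int(\dot V\wedge A+\dot A\wedge V)$ has a positive lower bound on $[3,t_0]$ for small $\rho$. This is possible by (\ref{EndsEq}), since $\dot V=\dot\psi(4)b_-+O(t_0-4)$ on $[4,t_0]$. For all large $K$ it follows that
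\begin{equation}\label{MeanEq}
\int_\Sigma G\ge1\qquad\text{for }3\le t\le L-3.
\end{equation}

\medskip\noindent
{\bf Step 3. The correction $w$.}
Choose a closed disc $D\subset\Sigma$ on which $b_-$ does not vanish, and a function $F:\Sigma\to[0,1]$ whose critical points all lie in the interior of $D$. For large $n$, a large multiple $\zeta$ of $e^{nF}{*}dF$ satisfies $dF\wedge\zeta\ge1$ and $d\zeta\ge1$ outside $D$. For $0\le t\le4$ put
$$w_-=\psi(t-2+F)\,\zeta,\qquad\Psi=(\psi+\dot\psi)(t-2+F).$$
Both vanish for $t\le1$. Moreover $|w_-|+|\dot w_-|\le C\Psi$ everywhere, and $dw_-\ge\Psi$ outside $D$. By (\ref{TailEq}), we can now fix $K$ so large that (\ref{MeanEq}) holds and $G/2\ge|dw_-|+\Psi$ on $D\times[1,4]$. Then
\begin{equation}\label{OuterEq}
G+dw_-\ge G/2+\Psi\qquad\text{on }\Sigma\times[0,4].
\end{equation}
The right side is at least $\psi(1)>1/3$ for $3\le t\le4$. Define $w_+$ in the same way at the other end, with $K$ large enough for both.

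For $3\le t\le L-3$, use the Green operator of $\Sigma$ to solve $dw_0=\int_\Sigma G-G$. The solution operator is linear, independent of $t$, and bounded from $C^j$ to $C^j$ for each $j\ge0$. So $w_0$ and $\dot w_0$ are bounded, and $G+dw_0\ge1$.

Let $w$ equal $w_-$ on $[0,3]$, $w_0$ on $[4,L-4]$, and $w_+$ on $[L-3,L]$. On the two remaining intervals, interpolate convexly using a fixed cutoff function of $t$. Then $G+dw\ge1/3$ on $\Sigma\times[3,L-3]$. Since $R$ is bounded there and $r\to0$, the gain is positive there for small $\rho$. On $\Sigma\times[0,3]$ we have $|R|\le C\Psi$, so (\ref{OuterEq}) gives
$$G+dw+rR\ge(G+\Psi)/2$$
for small $\rho$. By (\ref{TailEq}) this is nonnegative, and positive wherever $V\neq0$ or $w\ne0$.

The form $\beta$ vanishes to infinite order at both ends of $J$, so it extends by zero to a strict perturbation. By (\ref{EndsEq}), every zero of $a$ in $J$ has $5\le t\le L-5$, where the gain is positive. Finally, the derivatives of $KV+rw$ in $(x,t)$ of order at most $k$ are $O(\rho^{-\delta})$. So in the original coordinates the $C^k$ norm of $\beta$ is $O(\rho^{1-\delta-k\epsilon})$, which tends to $0$.
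\end{proof}

\begin{proof}[Proof of Proposition \ref{ClosedProp}]
We make three successive perturbations, each arbitrarily $C^\infty$-small. None creates a closed leaf.

First we make $\mathcal K$ nowhere dense. A {\it slab} is an embedded $\Sigma\times[0,1]$ whose levels are leaves. By Lemma \ref{HaefligerLemma}, if $\mathcal K$ has interior points then it contains a slab. Take a maximal family of slabs with disjoint interiors; it is countable. In each slab $a=0$, and we add $\beta=\varphi(z)(h+zb)$. Here $h\ne0$ and $b$ are as in Lemma \ref{TransversalLemma}, and $\varphi$ is positive on $(0,1)$ and flat at the ends. The functions $\varphi$ are taken so small that the sum over all slabs is $C^\infty$-small. The gain is $\varphi^2\,b\wedge h\geq 0$. The boundary of a slab still consists of leaves. A closed leaf inside it would project onto $\Sigma$, and so would contain a contact point. Hence there is no such leaf, and by maximality the new confoliation has no slab.

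Next we make the number of closed leaves finite. By Lemma \ref{HaefligerLemma}, the union of the neutral closed leaves is compact. Cover it by harmonic collars $N_1,\dots,N_m$ whose boundary levels are not leaves. Each $\mathcal K\cap N_i$ is open and closed in $\mathcal K$. So the sets $\mathcal K_i=(\mathcal K\cap N_i)-\bigcup_{j<i}N_j$ are disjoint compact unions of leaves. Apply Lemma \ref{FlatLemma} in $N_i$ to the flat levels in $\mathcal K_i$, with disjoint supports for different $i$. A surviving closed leaf was non-neutral or was a zero of finite order, so it is isolated. By compactness, finitely many survive.

Finally, give the remaining neutral closed leaves disjoint harmonic collars which meet no other closed leaf. In each, apply Lemma \ref{FiniteLemma} or Lemma \ref{FlatLemma}. No neutral closed leaf remains. The result either equals $\xi$ or has a contact point, so $M$ is not a minimal set. Fact \ref{ClassicalFact}(2) finishes the proof.
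\end{proof}

\section{Foliations without holonomy and the proof of Theorem \ref{ApproxThm}}\label{NoHolonomy}

In this section an {\it action} is an action of $\Z^k$, $k\ge1$, on $\R$ by increasing $C^\infty$ diffeomorphisms. Actions converge if their generators converge with all derivatives on compact sets. An orbit is {\it discrete} if it is locally finite in $\R$ and unbounded in both directions. The remaining case of Theorem \ref{ApproxThm} rests on the following.

\begin{proposition}\label{ActionProp}
Every free action is a limit of actions having a discrete orbit.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{ApproxThm} using Proposition \ref{ActionProp}]
By Fact \ref{ClassicalFact}, Proposition \ref{ClosedProp} and Theorem \ref{FamilyThm}, we need only consider a foliation $\xi$ without holonomy for which $M$ is minimal.

By Novikov's theorem on foliations without holonomy \cite{N} (see also \cite[Chapter VIII]{HH}), the lifted foliation of the universal cover is given by a smooth submersion $P:\widetilde M\to\R$. This submersion is equivariant for an epimorphism $\pi_1(M)\to\Z^k$ and a free action $\varrho$ of $\Z^k$. Minimality forces $k\ge2$, so $M\ne S^2\times S^1$.

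Let $\varrho'$ be an action near $\varrho$ with a discrete orbit $O$. We realize it by a foliation, following the Ehresmann--Thurston principle. Choose a compactly supported $\chi\ge0$ on $\widetilde M$ with $\sum_{g\in\pi_1(M)}\chi(gx)=1$. Let $P'(x)$ be the unique solution $y$ of
$$\sum_g\chi(gx)\big(\varrho'(g)y-P(gx)\big)=0 .$$
The left side has positive derivative in $y$, so $P'$ is smooth. Uniqueness shows that $P'$ is $\varrho'$-equivariant, and that $P'=P$ when $\varrho'=\varrho$. As $\varrho'\to\varrho$, the maps $P'$ converge smoothly to $P$ on compact sets. So $\ker dP'$ descends to a foliation $C^\infty$-close to $\xi$.

An element which shifts $O$ has no fixed point, so the invariant interval $P'(\widetilde M)$ is all of $\R$. Hence $P'^{-1}(O)$ descends to a nonempty union of closed leaves. The new foliation has no sphere leaf, since $M\neq S^2\times S^1$. Proposition \ref{ClosedProp} and Theorem \ref{FamilyThm} apply to it.
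\end{proof}

To prove Proposition \ref{ActionProp} we use two theorems about orientation preserving circle diffeomorphisms.

\begin{fact}\label{CircleFact}
(1) {\rm (Watanabe \cite{W})} If $f$ is $C^2$ and has no periodic point, then $\sup Df^{\pm n}=o(n^2)$.

(2) {\rm (Fayad--Khanin \cite{FK})} Let $f_1,\dots,f_d$, $d\geq 2$, be commuting $C^\infty$ diffeomorphisms with rotation numbers $\theta_i$. Suppose that for some $c,N>0$ we have $\max_i\operatorname{dist}(q\theta_i,\Z)\ge cq^{-N}$ for all integers $q\ge1$. Then the $f_i$ are simultaneously $C^\infty$-conjugate to rotations.
\end{fact}

When (2) does not apply, we shall find an element so close to the identity that it can be deleted from the action. The use of high derivatives together with nearly fixed points is modelled on the estimates of Herman and Yoccoz for one diffeomorphism \cite{Y}. An approximation result for commuting pairs, for a Baire-dense set of rotation numbers, is due to Benhenda \cite{Be}.

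Fix a free action, and identify elements of $\Z^k$ with diffeomorphisms. After a smooth conjugation, and an inversion if needed, the last generator is $x\mapsto x+1$. The other generators are then lifts of circle diffeomorphisms $f_1,\dots,f_d$, where $d=k-1$. The translation number is a homomorphism $\tau:\Z^k\to\R$. It is injective because the action is free, so the $f_i$ have no periodic points. Write $\theta_i$ for the translation numbers of their lifts, and $|\eta|$ for word length.

\begin{lemma}\label{DistortionLemma}
For each $m\ge1$ there is a constant $C_m$ with the following properties.

(1) $\sup|D^m\eta|\le C_m(1+|\eta|)^{C_m}$ for all $\eta\in\Z^k$.

(2) Let $\eta_i=g_i\circ\dots\circ g_1$, $0\le i\le n$, where each $g_i$ is a generator or the inverse of one. If $J$ is an interval with $s=\sum_{i=0}^n|\eta_i(J)|\le1$, then $|D^m\eta_n|\le C_m(s/|J|)^m$ on $J$.
\end{lemma}

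\begin{proof}
Both parts follow by induction on $m$ from
\begin{equation}\label{ChainEq}
D^m\log D\eta_i=\sum_{l<i}D^m\big((\log Dg_{l+1})\circ\eta_l\big).
\end{equation}
Each summand is a bounded combination of products $D^{m_1}\eta_l\cdots D^{m_j}\eta_l$ with $m_1+\dots+m_j=m$. Also, $D^{m+1}\eta_i/D\eta_i$ is a universal polynomial, of total order $m$, in the derivatives of $\log D\eta_i$. So (1) follows from its case $m=1$, which follows from Fact \ref{CircleFact}(1) and commutativity.

For (2) we prove that on $J$
$$|D^m\eta_i|\le C_m\,|\eta_i(J)|\,s^{m-1}/|J|^{m}.$$
For $m=1$ this holds because $\log D\eta_i$ varies by at most $Cs$ on $J$. Given the estimate up to order $m$, the $l$th summand in (\ref{ChainEq}) is at most $C|\eta_l(J)|s^{m-1}/|J|^m$. So the sum is at most $C(s/|J|)^m$, and the estimate of order $m+1$ follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ActionProp}]
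We use induction on $k$, the case $k=1$ being clear. Let $k=2$. The rotation number of $f_1+s$ is continuous in $s$, and strictly increasing at $s=0$ because $\theta_1$ is irrational. So it is rational for arbitrarily small $s$, and a periodic orbit lifts to a discrete orbit.

Let $k\ge3$. If Fact \ref{CircleFact}(2) applies, we conjugate to translations and approximate these by rational ones. Otherwise there is a sequence of primitive integer vectors $(p_1,\dots,p_d,q)$ with $q\to\infty$, for which $\max_i|q\theta_i-p_i|$ is {\it negligible}. By this we mean $O(q^{-N})$ along the sequence, for every $N$. For $n\in\Z^k$ put $\ell(n)=n_1p_1+\dots+n_dp_d+n_kq$. If $|n|$ is polynomially bounded in $q$, then $\tau(n)-\ell(n)/q$ is negligible.

There are more than $q$ integer pairs in $[0,\sqrt q\,]^2$, so two of them give the same value of $n_1p_1+n_2p_2$ modulo $q$. Hence there is a primitive $\gamma\in\Z^k$ with $\ell(\gamma)=0$ and $|\gamma|=O(\sqrt q)$.

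\medskip\noindent
{\bf Claim.} {\it The quantity $\sup|\gamma-\id|$ is negligible.}

\medskip
We first finish the proof assuming the claim. Since $\gamma$ is primitive, there is a homomorphism $\nu:\Z^k\to\Z$ with $\nu(\gamma)=1$ and coefficients $O(|\gamma|)$. For a generator $e_i$, the periodic function $\gamma^{-\nu(e_i)}-\id$ is negligible by the claim. Its derivatives are polynomially bounded by Lemma \ref{DistortionLemma}(1). So they too are negligible, by interpolation. Therefore the actions with generators $e_i\circ\gamma^{-\nu(e_i)}$ converge to the given action. Each of them factors through the projection $n\mapsto n-\nu(n)\gamma$ onto $\ker\nu\cong\Z^{k-1}$, and $\ker\nu$ acts freely. By induction, each is a limit of actions with a discrete orbit.

\medskip\noindent
{\it Proof of Claim.}
Choose $\zeta\in\Z^k$ with $\ell(\zeta)=1$. Reducing its first $d$ entries modulo $q$ and adjusting the last, we may assume $|\zeta|=O(q)$. Fix $m\ge2$. Since $\tau(\zeta)-1/q$ is negligible, for large $q$ and all $x$ we have
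\begin{equation}\label{StepEq}
\zeta(x)>x,\qquad\zeta^{2q}(x)>x+1,\qquad\zeta^{q+m}(x)<x+2 .
\end{equation}
By Lemma \ref{DistortionLemma}(1), $D\zeta^j\le q^{C}$ for $|j|\le2q$, with $C$ independent of $m$. As $\gamma$ and $\zeta$ commute,
\begin{equation}\label{SpreadEq}
|\gamma(\zeta^jx)-\zeta^jx|\le q^C|\gamma(x)-x|\qquad\text{for }|j|\le2q .
\end{equation}

There is a point $x_0$ with $\gamma(x_0)-x_0=\tau(\gamma)$, and this number is negligible. By (\ref{SpreadEq}), $\gamma-\id$ is uniformly negligible at the points $x_j=\zeta^j(x_0)$, $0\le j\le2q$. By (\ref{StepEq}), some gap between consecutive $x_j$ is at least $1/(2q)$. So all these gaps are at least $q^{-C-1}/2$.

Put $J_j=[x_j,x_{j+m}]$ for $0\le j<q$. For any $\eta\in\Z^k$, the intervals $\eta(J_j)$ lie in $[\eta x_0,\zeta^{q+m}\eta x_0]$, and their interiors overlap at most $m$ at a time. So $\sum_j|\eta(J_j)|\le2m$ by (\ref{StepEq}). Write $\gamma$ as a word of length $O(\sqrt q)$, with partial products $\eta_i$. Averaging over $j$, we find an interval $J=J_j$ with
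$$s=\sum_i|\eta_i(J)|=O(q^{-1/2}).$$
Lemma \ref{DistortionLemma}(2) gives $|J|^m\sup_J|D^m\gamma|=O(q^{-m/2})$.

Now apply Lagrange interpolation to $\gamma-\id$ at $x_j,\dots,x_{j+m-1}$. The values are negligible and the nodes are polynomially separated, so the interpolating polynomial is negligible on $J$. The remainder is at most $|J|^m\sup_J|D^m\gamma|$. Thus $\gamma-\id=O(q^{-m/2})$ on $J$.

The intervals $\zeta^i(J)$, $0\le i\le2q$, cover a full period. So (\ref{SpreadEq}) gives $\sup|\gamma-\id|=O(q^{C-m/2})$. Since $m$ was arbitrary, the claim follows.
\end{proof}

\section{Proof of the Confoliation Deformation Theorem}\label{Proof}

We reduce the uniqueness assertion to the following theorem.

\begin{fact}[Vogel {\cite[Theorem 1.4]{V}}]\label{VogelFact}
Suppose that a confoliation has no sphere or torus leaf, and is neither a foliation by planes nor a foliation by cylinders. Then all contact structures in some $C^0$-neighborhood of it are isotopic.
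\end{fact}

The reduction uses one deformation which removes the torus leaves of $\xi$ and acts on all nearby contact structures by isotopies.

\begin{lemma}\label{TorusLemma}
Let $\xi$ be admissible. For the plane fields $\eta$ in a $C^1$-neighborhood of $\xi$ there are smooth paths $\eta^s$, $s\in[0,1]$, with $\eta^0=\eta$, such that:
\begin{enumerate}
\item[(1)] $\eta^1$ depends $C^0$-continuously on $\eta$;
\item[(2)] if $\eta$ is contact, so is every $\eta^s$;
\item[(3)] $\xi^1$ satisfies the hypotheses of Fact \ref{VogelFact}.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{HaefligerLemma}, the torus leaves form a compact set and each is isolated, so there are finitely many. Give them disjoint collars as in Lemma \ref{CollarLemma}(1). In each, $a=zh+O(z^2)$ with $h\ne0$ harmonic. Choose $b$ by Lemma \ref{TransversalLemma}, and shrink the collar so that $b\wedge a'\ge c|b|$ with $c>0$. Integration gives $z\,b\wedge a\ge cz^2|b|$. Let $\varphi(z)\ge0$ be supported in the interior of the collar, equal to $1$ near $0$, with $z\varphi'\le0$.

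Write $\eta=\ker(dz+\tilde a)$ in the collars. Put $\eta^s=\ker(dz+\tilde a-s\varphi b)$ there, and $\eta^s=\eta$ elsewhere. Property (1) is clear. By (\ref{ShearEq}), the gain is
$$s\,(\varphi\; b\wedge\tilde a'-\varphi'\;b\wedge\tilde a).$$
If $\tilde a$ is $C^1$-close to $a$, then $b\wedge\tilde a'\ge c|b|/2$. Also $z\,b\wedge\tilde a\ge0$ on the support of $\varphi'$, where $|z|$ is bounded below. So the gain is at least $sc\varphi|b|/2$, which proves (2).

For $\eta=\xi$ and $s=1$ the perturbation is strict, and it does not vanish identically on any torus leaf. So $\xi^1$ is a confoliation without sphere or torus leaves. Either $\xi^1=\xi$, or $\xi^1$ has contact points and is not a foliation. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
An admissible $\xi$ is a $C^\infty$-limit of contact structures by Theorem \ref{ApproxThm}. Let $U$ be a neighborhood of $\xi^1$ as in Fact \ref{VogelFact}. Choose a $C^1$-open neighborhood $\mathcal V(\xi)$ on which Lemma \ref{TorusLemma} applies and $\eta^1\in U$. By Gray's theorem, each contact structure $\eta\in\mathcal V(\xi)$ is isotopic to $\eta^1$. So all these contact structures are isotopic, which proves (1).

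If $\xi'\in\mathcal V(\xi)$ is admissible, then $\mathcal V(\xi)\cap\mathcal V(\xi')$ contains a contact structure, by Theorem \ref{ApproxThm} applied to $\xi'$. Hence $[\xi']=[\xi]$. So $[\xi]$ is locally constant in the $C^1$ topology. For a contact structure it is the usual isotopy class, and (2) follows.
\end{proof}

\section{Two examples in $T^3$}\label{Examples}

Let $T^3=(\R/2\pi\Z)^3$ and $\zeta_n=\ker(\sin nz\,dx+\cos nz\,dy)$ for $n\ge1$. These contact structures are pairwise non-diffeomorphic \cite{K}. It is known that arbitrary paths of confoliations can change the contact structure \cite[Proposition 2.3.2]{ET}. Our first example shows that one neutral torus, at one instant, is enough.

\begin{ex}
For $|t|\le1/2$ put
$$H_t(z)=e^{iz}(1-\cos z+t+2it\sin z),\qquad a_t=\operatorname{Im}H_t\,dx+\operatorname{Re}H_t\,dy,$$
and $\xi_t=\ker(dz+a_t)$. Then
$$Q=\operatorname{Im}(\overline{H_t}H_t')=(1-\cos z)^2+t^2(1+2\cos z+4\sin^2z).$$
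Considering the cases $\cos z\ge0$ and $\cos z<0$ separately, we see that $Q>0$ except when $t=z=0$. So $\xi_t$ is contact for $t\neq0$, and $\xi_0$ is contact outside the neutral torus leaf $\{z=0\}$.

For $t\ne0$, all the forms $s\,dz+a_t$, $s\in[0,1]$, are contact. By Gray's theorem $\xi_t$ is isotopic to $\ker a_t$, hence to $\zeta_n$, where $n$ is the winding number of $H_t$. This number is $1$ for $t>0$ and $2$ for $t<0$. So both parts of Theorem \ref{MainThm} fail if neutral tori are allowed.
\end{ex}

The second example is well known; compare \cite{V}.

\begin{ex}
An irrational linear foliation of $T^3$ has no closed leaf, and its leaves are all planes or all cylinders. It is a $C^\infty$-limit of rational linear foliations. Each of these is linearly equivalent to $\ker dz$, which for every $n$ is the limit, as $\epsilon\to0$, of the contact structures $\ker\big(dz+\epsilon(\sin nz\,dx+\cos nz\,dy)\big)$. Thus every $C^\infty$-neighborhood of the irrational foliation contains a copy of every $\zeta_n$. So Theorem \ref{MainThm}(1) fails without condition (2) of Definition \ref{AdmissibleDef}.
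\end{ex}

\end{document}
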